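# The scaling hypothesis for Smoluchowski's coagulation equation with the sum kernel $x^\lambda+y^\lambda$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the dynamical scaling hypothesis for Smoluchowski's equation with kernel $x^\lambda+y^\lambda$, for every $\lambda\in(0,1)$. There is exactly one self-similar profile of unit mass, and it attracts every finite-mass solution in the natural well-posedness class. We also classify all self-similar profiles, including those with fat tails, and determine their domains of attraction. Under moment assumptions we obtain an algebraic rate of convergence and the anomalous decay law for the number of clusters. The unit-mass profile also describes the Marcus–Lushnikov particle system at all times $1\ll t\ll N^{1-\lambda}$. The proof is non-perturbative and rests on a maximum principle for the linearized equation.

## 1. Introduction

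### 1.1. The problem and earlier work

Smoluchowski's equation for the concentration $c_t(dx)$ of clusters of mass $x>0$ is, in weak form,

$$
\frac{d}{dt}\int\phi\,dc_t=\frac12\iint K(x,y)\,[\phi(x+y)-\phi(x)-\phi(y)]\,c_t(dx)\,c_t(dy).\tag{1.1}
$$

For a large class of kernels of homogeneity $\lambda\in(0,1]$, Fournier and Laurençot [FL2] proved well-posedness among measures with a finite moment of order $\lambda$. Cepeda [Ce] extended this to coagulation with multiple fragmentation. The central question about long-time behaviour is the *scaling hypothesis*: after rescaling, solutions of (1.1) should converge to a universal self-similar profile [DE, Al].

The best previous results are the following.

* **Solvable kernels.** For $K=2$, $x+y$ and $xy$ the equation can be solved explicitly. Menon and Pego [MP] classified the profiles and their domains of attraction.
* **Existence of profiles.** For broad classes of other kernels, profiles of finite mass exist [FL1, EMR], as do profiles with fat tails [NV].
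* **Uniqueness of profiles.** This is known for small perturbations of the constant kernel [NTV, Th1, Th2], and for $K=2(xy)^{-\alpha}$ in the finite-mass case [La].
* **Convergence.** Cañizo and Throm [CT] proved it for $K=2+\varepsilon W$, with $W$ bounded and homogeneous of degree zero and $\varepsilon$ small. For the diagonal kernel it can fail [LNV].

This paper treats the sum kernel

$$
K(x,y)=x^\lambda+y^\lambda,\qquad 0<\lambda<1,
$$

a standard non-solvable model. Any finite-mass profile $g$ behaves like a multiple of $x^{-\tau}$ near $0$, where

$$
\tau=2-(1-\lambda)\int x^\lambda\,dg\ \in(1,1+\lambda).\tag{1.2}
$$

This was predicted in [DE] and proved in [FL3]. The exponent is not determined by dimensional analysis. Cañizo and Mischler [CM] proved that two profiles with the same mass *and the same $\tau$* coincide, and conjectured that the mass alone suffices.

We prove that conjecture and the scaling hypothesis for this kernel. To our knowledge, this is the first proof of the scaling hypothesis for a non-solvable kernel outside a perturbative regime.

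### 1.2. Setting

Write $M_p(c)=\int x^p\,dc$. Let $\mathcal M_\lambda$ be the set of nonzero nonnegative measures on $(0,\infty)$ with $M_\lambda(c)<\infty$. Let $\mathcal H_\lambda$ be the set of $\phi:[0,\infty)\to\mathbb R$ with $\phi(0)=0$ and finite $\lambda$-Hölder seminorm $[\phi]$. For such $\phi$, the integrand on the right of (1.1) is at most $4[\phi](xy)^\lambda$ in absolute value.

A *solution* on a time interval is a family $c_t\in\mathcal M_\lambda$ such that $M_\lambda(c_t)$ is locally bounded and (1.1) holds for all $\phi\in\mathcal H_\lambda$. Put

$$
d_\lambda(c,\tilde c)=\int_0^\infty x^{\lambda-1}\,|c((x,\infty))-\tilde c((x,\infty))|\,dx .
$$

Our proofs use only one earlier result on coagulation.

**Theorem A** ([FL2]; also [Ce, Theorem 2.5 and (4.3)] with no fragmentation). *Each $c_0\in\mathcal M_\lambda$ generates a unique solution on $[0,\infty)$. Any two solutions satisfy*

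$$
d_\lambda(c_t,\tilde c_t)\le d_\lambda(c_0,\tilde c_0)\exp\Big(C_\lambda\int_0^tM_\lambda(c_u+\tilde c_u)\,du\Big).
$$

For $\phi\in C^1(0,\infty)$ with $\phi(0+)=0$, Fubini's theorem gives

$$
\Big|\int\phi\,d(c-\tilde c)\Big|\le \sup_x|x^{1-\lambda}\phi'(x)|\;d_\lambda(c,\tilde c).\tag{1.3}
$$

We say that $c^n\to c$ in $\mathcal M_\lambda$ if one of the following equivalent conditions holds:

* $d_\lambda(c^n,c)\to0$;
* $\int x^\lambda e^{-qx}dc^n\to\int x^\lambda e^{-qx}dc$ for all $q\ge0$;
* $x^\lambda c^n\to x^\lambda c$ narrowly, that is, against bounded continuous functions on $(0,\infty)$.

The equivalence follows from (1.3), the continuity theorem for Laplace transforms, and Scheffé's lemma.

For $T,s>0$ define the rescaling $S_{T,s}$ by

$$
\int\phi\,d(S_{T,s}c)=Ts^\lambda\int\phi(x/s)\,c(dx).
$$

If $c_t$ is a solution, so is $t\mapsto S_{T,s}c_{Tt}$. A measure $g\in\mathcal M_\lambda$ is a *profile* with exponent $\beta\in\mathbb R$ if $t\mapsto S_{t,t^\beta}^{-1}g$ is a solution on $(0,\infty)$. For densities, this solution is $t^{-1-\beta(1+\lambda)}g(x/t^\beta)$. The *dilates* $S_{1,a}g$ of a profile are again profiles.

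The *Bernstein transform* of $c$ is

$$
B_c(q)=\int(1-e^{-qx})\,c(dx).
$$

### 1.3. Results

Throughout, $\lambda\in(0,1)$ is arbitrary.

**Theorem 1 (uniqueness and classification).**

**(a)** *For each $\rho\in(\lambda,1]$ there is exactly one solution on $(0,\infty)$ such that*

$$
\lim_{t\downarrow0}B_{c_t}(q)=q^\rho\qquad\text{for all }q>0.\tag{1.4}
$$

*It is self-similar with exponent $1/(\rho-\lambda)$. Its profile $g_\rho$ satisfies $B_{g_\rho}(q)\sim q^\rho$ as $q\to0$.*

**(b)** *Every profile is a dilate of some $g_\rho$. In particular, $g_1$ is the only profile of mass one, and the exponent $\tau$ in (1.2) depends only on $\lambda$.*

For $\rho=1$, condition (1.4) says that the solution starts from a unit mass of infinitesimal clusters.

**Theorem 2 (scaling hypothesis and domains of attraction).** *Let $c_t$ be the solution with initial datum $c_0\in\mathcal M_\lambda$.*

**(a)** *Suppose $M_1=M_1(c_0)<\infty$, and set $s(t)=(M_1t)^{1/(1-\lambda)}$. Then $S_{t,s(t)}c_t\to g_1$ in $\mathcal M_\lambda$ as $t\to\infty$. Moreover, for every bounded continuous $f$,*

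$$
\frac1{M_1}\int f\big(x/s(t)\big)\,x\,c_t(dx)\longrightarrow\int f(x)\,x\,g_1(dx).\tag{1.5}
$$

**(b)** *More generally, suppose $B_{c_0}$ is regularly varying at $0$ with index $\rho\in(\lambda,1]$. Choose $s(t)\to\infty$ with $t\,s(t)^\lambda B_{c_0}(1/s(t))\to1$. Then $S_{t,s(t)}c_t\to g_\rho$ in $\mathcal M_\lambda$.*

**(c)** *Conversely, suppose that for some function $s(t)>0$, the law of $x/s(t)$ under $x^\lambda c_t(dx)/M_\lambda(c_t)$ converges narrowly to a probability measure on $(0,\infty)$. Then $B_{c_0}$ is regularly varying at $0$ with some index $\rho\in(\lambda,1]$.*

By Karamata's theorems [BGT], the hypothesis in (b) means that $x\mapsto\int_{(0,x]}y\,c_0(dy)$ is regularly varying at infinity with index $1-\rho$.

**Theorem 3 (rate and anomalous decay).** *Suppose $M_1(c_0)=1$ and $M_0(c_0)+M_2(c_0)<\infty$. There are $C,\delta,a>0$, depending on $\lambda$ and $c_0$, such that with $s=(1+t)^{1/(1-\lambda)}$,*

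$$
\sup_{q>0}q^{-\lambda}\big|sB_{c_t}(q/s)-B_{g_1}(q)\big|\le C(1+t)^{-\delta}\qquad(t\ge0),
$$

*and $M_0(c_t)\sim a\,t^{-(2-\tau)/(1-\lambda)}$ as $t\to\infty$.*

**Theorem 4 (universality).**

**(a)** *Start with $N$ particles of mass one, and let each pair with masses $x,y$ merge at rate $K(x,y)/N$. Let $X_i(t)$ be the masses at time $t$. Suppose $T_N\to\infty$ and $T_N=o(N^{1-\lambda})$, and set $s_N=T_N^{1/(1-\lambda)}$. Then for every bounded continuous $f$,*

$$
\frac1N\sum_iX_i(T_N)\,f\big(X_i(T_N)/s_N\big)\longrightarrow\int f(x)\,x\,g_1(dx)\quad\text{in probability.}
$$

**(b)** *Let $\tilde K$ be a symmetric measurable kernel with $K/a\le\tilde K\le aK$ for some $a\ge1$. Suppose $s^{-\lambda}\tilde K(sx,sy)\to K(x,y)$ locally uniformly on $(0,\infty)^2$ as $s\to\infty$. Then (1.5) holds for every finite-mass solution on $[0,\infty)$ of (1.1) with kernel $\tilde K$.*

The usual hydrodynamic limits [No, CF] concern bounded time intervals. Part (a) covers all later times until clusters become macroscopic.

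### 1.4. Method

The Bernstein transform satisfies $\partial_t\log B=G-M_\lambda$, where $G$ is a one-sided fractional derivative of $B$. Let $v$ be a first variation of $\log B$. The symmetries $c_t\mapsto c_{t+h}$ and $c_t\mapsto ac_{at}$ produce variations that lie, at each time, in the span of $1$ and $G$. The quantity

$$
k=v-G\,\frac{\partial_qv}{\partial_qG}
$$

is constant in $q$ exactly on this span.

The main observation, Proposition 4.2, is that $k$ solves the Kolmogorov equation of a Markov jump process, up to an additive function of time. This holds along arbitrary solutions, not only near a profile. A Harris-type argument gives decay of $k$, and integration along a segment of initial data gives a global contraction estimate.

The use of Bernstein transforms and regular variation follows [MP]. The Harris argument is a maximum-principle version of the weighted-oscillation proof of Hairer and Mattingly [HM]. The identity for $k$ uses the form of the sum kernel, and we make no claim about general homogeneous kernels.

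## 2. The Bernstein transform

Let $\Gamma_\lambda=\Gamma(1-\lambda)$ and $j(r)=\lambda r^{-1-\lambda}/\Gamma_\lambda$, so that $x^\lambda=\int_0^\infty(1-e^{-rx})j(r)\,dr$. Define

$$
\mathcal Df(q)=\int_0^\infty[f(q+r)-f(q)]\,j(r)\,dr .
$$

For $c\in\mathcal M_\lambda$ write $B=B_c$ and $M=M_\lambda(c)$. With primes denoting $q$-derivatives, put

$$
G(q)=\int x^\lambda e^{-qx}dc,\qquad H=-G',\qquad F=M-G,\qquad P=qB'/B .
$$

The function $B$ is increasing and concave. The functions $G$ and $H$ are positive, decreasing and convex. Comparing integrands gives

$$
0<P\le1,\qquad B\le Mq^\lambda,\qquad qH(q)\le F(q),\qquad qH(q)\le G(q/2),\qquad q^i|B^{(i)}|\le C_iB .
$$

By dominated convergence, $q^{-\lambda}B(q)\to0$ both as $q\to0$ and as $q\to\infty$. By Tonelli's theorem,

$$
G=\mathcal DB,\qquad M=\int_0^\infty Bj,
$$

$$
F(q)=\int_0^\infty[B(q)+B(r)-B(q+r)]\,j(r)\,dr\le\int_0^\infty\min\{B(q),B(r)\}\,j(r)\,dr.\tag{2.1}
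$$

The bracket in (2.1) is nonnegative. In particular, for $\rho>\lambda$,

$$
B(q)\le aq^\rho\text{ for all }q\quad\Longrightarrow\quad F(q)\le C_{\lambda,\rho}\,a\,q^{\rho-\lambda}.\tag{2.2}
$$

We use standard facts on Bernstein functions [SSV, Chapter 3]. These are the nonnegative functions with completely monotone derivative. Equivalently, they have the form $a+bq+\int(1-e^{-qx})\,dc$ with $a,b\ge0$ and $c\geq 0$. They are closed under composition and finite pointwise limits.

**Lemma 2.1.** *Suppose $G(q)\le aq^{-\lambda}B(q)$ for $q\ge1$, and let $\eta=\lambda/(1+a\Gamma_\lambda)$. Then $B(q)\le\Gamma_\lambda Mq^{\lambda-\eta}$ for $q\ge1$.*

*Proof.* Let $I(q)=\int_q^\infty Bj$. Since $G(q)=\int_q^\infty[B(r)-B(q)]j(r-q)\,dr$ and $j(r-q)\ge j(r)$, we have

$$
q^{-\lambda}B(q)/\Gamma_\lambda\le I(q)\le G(q)+q^{-\lambda}B(q)/\Gamma_\lambda .
$$

Also $-qI'=\lambda q^{-\lambda}B/\Gamma_\lambda$. Hence $\eta I\le-qI'$ for $q\ge1$, so $I(q)\le Mq^{-\eta}$. ∎

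Along a solution we write $B(t,q)$, $G(t,q)$, $M(t)$, and so on. For $q>0$, the functions $B$, $G$ and all their $q$-derivatives are integrals of test functions in $\mathcal H_\lambda$. They are jointly continuous and $C^1$ in $t$. The function $M$ is also $C^1$, and $t\mapsto c_t$ is continuous in $\mathcal M_\lambda$.

**Lemma 2.2.** *Every solution satisfies*

$$
\partial_tB=-BF,\qquad\partial_tP=-qH,\qquad\partial_tG=\mathcal D(BG)-MG,\tag{2.3}
$$

$$
\frac{1-\lambda}2\le\frac d{dt}\frac1M\le1,\tag{2.4}
$$

$$
\partial_t(G/B)\le0.\tag{2.5}
$$

*Finite mass is conserved.*

*Proof.* For $\phi=1-e^{-qx}$, the bracket in (1.1) equals $-(1-e^{-qx})(1-e^{-qy})$. This gives the first identity in (2.3). The second follows by differentiating $\partial_t\log B=-F$ in $q$. The third follows by applying $\mathcal D$ to the first.

The ratio $B(t,q)/B(t_0,q)=\exp(-\int_{t_0}^tF)$ tends to $1$ as $q\to0$. Hence $M_1=\lim_{q\to0}B/q$ is conserved.

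Taking $\phi=x^\lambda$ gives

$$
-\frac{dM}{dt}=\iint\omega(x,y)(xy)^\lambda\,dc_t\,dc_t,\qquad
\omega=\frac{K(x,y)\,[x^\lambda+y^\lambda-(x+y)^\lambda]}{2(xy)^\lambda}.\tag{2.6}
$$

For $x\le y$, the bracket lies in $[(1-\lambda)x^\lambda,x^\lambda]$ and $K$ lies in $[y^\lambda,2y^\lambda]$. So $(1-\lambda)/2\le\omega\le1$, which proves (2.4).

For $\phi=x^\lambda e^{-qx}$, subadditivity of $x^\lambda$ gives

$$
\phi(x+y)-\phi(x)-\phi(y)\le-\phi(x)(1-e^{-qy})-\phi(y)(1-e^{-qx}).
$$

By symmetry and $K(x,y)\ge y^\lambda$, we get $\partial_tG\le-GF$. Together with $\partial_tB=-BF$, this proves (2.5). ∎

**Lemma 2.3.** *Let $(c_t)_{t>0}\subset\mathcal M_\lambda$ have $M$ locally bounded and $B$ continuous. If $\partial_tB=-BF$ holds in time-integrated form, then $c_t$ is a solution.*

*Proof.* The integrated form of (1.1) holds for $\phi=\psi(e^{-x})$ whenever $\psi$ is a polynomial with $\psi(1)=0$. Since $[\psi(e^{-x})]\le\|\psi'\|_\infty$, it extends to all $\psi\in C^1[0,1]$ with $\psi(1)=0$. This covers every eventually constant $\phi\in C^1[0,\infty)$ with $\phi(0)=0$.

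By truncation and mollification, any $\phi\in\mathcal H_\lambda$ is a pointwise limit of such functions with bounded Hölder seminorms. Dominated convergence gives the integrated equation for $\phi$. It follows that $c_t$ is continuous in $\mathcal M_\lambda$. The right side of (1.1) is then continuous in $t$, so (1.1) holds. ∎

## 3. A priori bounds

Fix $\rho\in(\lambda,1]$ and $\beta=1/(\rho-\lambda)$. Put $\nu=\rho-\lambda$ if $\rho<1$, and $\nu=1$ if $\rho=1$. For $A\ge1$, let $\mathcal K_A$ be the set of $c\in\mathcal M_\lambda$ satisfying:

* **(K1)** $M\le A$.
* **(K2)** $G(q)\le Aq^{-\lambda}B(q)$ for $q\ge1$.
* **(K3)** $B(q)\sim q^\rho$ as $q\to0$, and $|P(q)-\rho|\le Aq^\nu$ for $q\le1$.

This set is convex, because the value $P(q)$ for a mixture of two measures lies between their values of $P(q)$.

In Sections 3–5, constants depend only on $\lambda,\rho,A$ unless a subscript shows further dependence. By (K1) and (K3), members of $\mathcal K_A$ satisfy $B\le Cq^\rho$ for all $q$, and $B\ge q^\rho/C$ for $q\le1$.

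We start solutions at time $1$. Hats denote quantities associated with $\hat c_t=S_{t,t^\beta}c_t$. With $\xi=qt^\beta$,

$$
\hat B(t,\xi)=t^{\beta\rho}B(t,q),\qquad\hat G(t,\xi)=tG(t,q),\qquad\hat M=tM .
$$

**Lemma 3.1.** *There are $C$ and $\eta\in(0,\lambda)$ such that, if $c_1\in\mathcal K_A$, then for all $t\ge1$:*

1. *$1/C\le\hat M\le C$.*
2. *$\hat B\le C\xi^\rho$ for all $\xi$, and $\hat B\ge\xi^\rho/C$ for $\xi\le1$.*
3. *$\hat G\le C\xi^{-\lambda}\hat B$ and $\hat B\le C\xi^{\lambda-\eta}$ for $\xi\ge1$.*

*Proof.* Part 1 follows from (2.4) and $1/C\le B(1,1)\le M(1)\le A$.

Since $B$ decreases in time, $B\le Cq^\rho$. By (2.2) and (2.3),

$$
B(t,q)\ge B(1,q)\exp(-Ctq^{\rho-\lambda}).
$$

This proves part 2.

For $q\ge1$, (2.5) and (K2) give $G/B\le Aq^{-\lambda}$ at all times. For $t^{-\beta}\le q\le1$, let $t_q=q^{\lambda-\rho}\in[1,t]$. By (2.5) and parts 1 and 2,

$$
\frac{G(t,q)}{B(t,q)}\le\frac{M(t_q)}{B(t_q,q)}\le\frac C{t_q\,q^\rho}=Cq^{-\lambda}.\tag{3.1}
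$$

This is the first assertion of part 3. The second follows by applying Lemma 2.1 to $\hat c_t$. ∎

## 4. A maximum principle for the linearized equation

In this section $c_t$ is a solution with $c_1\in\mathcal K_A$. We often omit the time variable.

### 4.1. A jump operator

For $0<q<z$ and $r>q$, define

$$
J(q,r)=j(r-q)+\frac{G(q)}{H(q)}\,|j'(r-q)|,
$$

$$
Q(q,z)=\frac{H(z)}{G(z)^2}\int_z^\infty B(r)G(r)J(q,r)\,dr,\qquad
Q_0(z)=\frac{H(z)}{G(z)^2}\int_z^\infty B(r)G(r)j(r)\,dr .
$$

Since $j$ is decreasing,

$$
Q(q,z)\ge Q_0(z)>0.\tag{4.1}
$$

Define

$$
\mathcal L\psi(q)=\int_q^\infty[\psi(z)-\psi(q)]\,Q(q,z)\,dz,\qquad
\kappa(t,q)=\int_q^\infty Q_0(z)\,dz .
$$

Because $H/G^2=(1/G)'$, we have

$$
G(r)\int_q^r\frac H{G^2}=1-\frac{G(r)}{G(q)}.\tag{4.2}
$$

Set $\gamma=\eta/2$ and $V(t,q)=(qt^\beta)^\gamma$.

**Lemma 4.1.**

**(a)** *There is $C_0$ such that $t\,\mathcal LV\le C_0$ and $t\int_0^\infty(1+V)Q_0\le C_0$ for all $t\ge1$.*

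**(b)** *For each $\xi>0$ there is $\kappa_\xi>0$ such that $t\,\kappa(t,q)\ge\kappa_\xi$ whenever $t\ge1$ and $0\le qt^\beta\le\xi$.*

*Proof.* (a) Convexity of $G$ gives

$$
1-\frac{G(r)}{G(q)}\le\min\Big\{1,\ (r-q)\frac{H(q)}{G(q)}\Big\}.
$$

Hence $(1-G(r)/G(q))\,J(q,r)\le(2+\lambda)j(r-q)$. Exchange the integrals in $\mathcal LV$, use (4.2) and the monotonicity of $V$, and rescale. With $\xi=qt^\beta$, this gives

$$
t\,\mathcal LV(q)\le(2+\lambda)\int_\xi^\infty\hat B(r)(r^\gamma-\xi^\gamma)\,j(r-\xi)\,dr .
$$

By Lemma 3.1,

$$
\hat B(r)\le C\min\{r^\lambda,r^{\lambda-2\gamma}\}\le Cr^{\lambda-\gamma}.\tag{4.3}
$$

The range $\xi<r<2\xi$ therefore contributes at most $C\xi^{\lambda-1}\int_0^\xi u^{-\lambda}du\le C$. The range $r>2\xi$ contributes at most

$$
C\int_0^\infty\hat B(r)\,r^\gamma j(r)\,dr\le C\int_0^\infty\min\{r^\gamma,r^{-\gamma}\}\frac{dr}r\le C .
$$

In the same way, $t\int(1+V)Q_0\le\int\hat B(r)(1+r^\gamma)j(r)\,dr\le C$.

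(b) By (2.2) and Lemma 3.1, there is $\xi_0>0$, independent of $t$, with $\hat G(\xi_0)\ge\hat M/2$. Jensen's inequality for the probability measure $x^\lambda\hat c_t/\hat M$ gives

$$
\hat G(\xi)\ge\hat M\,2^{-\max\{1,\,\xi/\xi_0\}}.
$$

On the other hand, $\hat G(r)\le Cr^{-\eta}$ for $r\ge1$. So there is $r_\xi\ge\max\{1,\xi\}$, independent of $t$, such that $\hat G(r)\le\hat G(\xi)/2$ for $r\ge r_\xi$. By (4.2),

$$
t\,\kappa(t,\xi t^{-\beta})=\int_\xi^\infty\hat B(r)\Big(1-\frac{\hat G(r)}{\hat G(\xi)}\Big)j(r)\,dr\ge\frac{\hat B(1)}2\int_{r_\xi}^\infty j .
$$

Since $\hat B(1)\ge1/C$ and $\kappa$ decreases in $q$, this proves (b). ∎

Part (a) also shows that $\mathcal L\psi(q)$ converges absolutely when $\psi$ is $C^1$ and $O(1+V)$ on $[q,\infty)$. Indeed, $|\psi(z)-\psi(q)|$ is then bounded by a multiple of $V(z)-V(q)$.

### 4.2. The key identity

The linearization of $\partial_t\log B=\mathcal DB-\int Bj$ is

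$$
\partial_tv=\mathcal D(Bv)-m(t),\qquad m(t)=\int_0^\infty Bvj.\tag{4.4}
$$

Given $v$, put

$$
k=v+\frac GH\,v',\qquad\text{so that}\qquad\Big(\frac vG\Big)'=k\,\frac H{G^2}.\tag{4.5}
$$

We call a solution of (4.4) on $[1,\infty)\times(0,\infty)$ *admissible* if, for all $T>1$ and $q_0>0$:

* each $q^i\partial_q^iv$, $i\ge0$, is continuous and bounded on $[1,T]\times(0,\infty)$;
* $v(t,0+)=0$ for every $t$;
* $k$ is bounded on $[1,T]\times[q_0,\infty)$.

These bounds are only qualitative; their sizes do not enter the estimates below. For admissible $v$, dominated convergence shows that $m$, $\partial_tv$ and $\partial_tv'=\mathcal D((Bv)')$ are continuous.

**Proposition 4.2.** *If $v$ is admissible, then*

$$
\partial_tk=\mathcal Lk-m(t).\tag{4.6}
$$

*Proof.* Fix $(t,q)$, and let $a$ be the number $v'(q)/H(q)$. At this time define functions of $r>0$ by

$$
R(r)=v(r)+aG(r)-k(q),\qquad X(r)=\partial_tv(r)+a\,\partial_tG(r).
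$$

Then $R(q)=R'(q)=0$. By (4.5), $(R/G)'=(k-k(q))H/G^2$, so

$$
R(r)=G(r)\int_q^r[k(z)-k(q)]\frac{H(z)}{G(z)^2}\,dz.\tag{4.7}
$$

Differentiating the definition of $k$ in time, and using $H=-G'$, gives

$$
\partial_tk(q)=X(q)+\frac{G(q)}{H(q)}X'(q).
$$

By (4.4), (2.3) and $\mathcal DB=G$,

$$
X=\mathcal D(BR)+\big(k(q)-aM\big)G-m .
$$

The operator $1+(G/H)\partial_q$ annihilates $G$ and fixes constants. It remains to apply it to $\mathcal D(BR)$.

The function $BR$ vanishes to second order at $q$ and is $O(r^\lambda)$ at infinity. Therefore

$$
\mathcal D(BR)(q)=\int_q^\infty(BR)(r)\,j(r-q)\,dr,
$$

and an integration by parts, with no boundary terms, gives

$$
(\mathcal D(BR))'(q)=\int_q^\infty(BR)'(r)\,j(r-q)\,dr=\int_q^\infty(BR)(r)\,|j'(r-q)|\,dr .
$$

Thus

$$
\partial_tk(q)=\int_q^\infty B(r)R(r)J(q,r)\,dr-m .
$$

Insert (4.7) and exchange the integrals to obtain (4.6). ∎

### 4.3. Decay

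**Proposition 4.3.** *There are $C,\delta>0$ with the following property. If $v$ is admissible and $|k(1,\cdot)|\le\Lambda$ for some $\Lambda>0$, then*

$$
|v(t,q)|\le C\Lambda t^{-\delta}\,(1+V(t,q))\qquad(t\ge1,\ q>0).
$$

*Proof.* Choose $\xi_1$ with $\beta\gamma\xi_1^\gamma/2>2C_0+2$. Put

$$
\kappa_*=\kappa_{\xi_1},\qquad
\varepsilon=\min\Big\{1,\frac{\kappa_*}{2C_0+2}\Big\},\qquad
\delta=\min\Big\{\varepsilon,\frac{\beta\gamma}2\Big\},\qquad W=1+\varepsilon V .
$$

Note that $\delta\le\kappa_*/2$.

*Step 1: the oscillation of $k$ decays.* We claim that

$$
Z(t,q_1,q_2):=k(t,q_1)-k(t,q_2)-\Lambda t^{-\delta}\,[W(t,q_1)+W(t,q_2)]<0.\tag{4.8}
$$

Fix $q_0>0$ and restrict to $q_1,q_2\ge q_0$. No boundary condition at $q_0$ is needed, because $\mathcal L\psi(q)$ only involves $\psi$ on $[q,\infty)$.

We have $Z<0$ at $t=1$. Also $Z\to-\infty$ as $\max\{q_1,q_2\}\to\infty$, locally uniformly in $t$. If (4.8) fails, there is therefore a first time $t>1$ at which $Z$ vanishes at some point $(q_1,q_2)$. At that point $\partial_tZ\ge0$.

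The functions $D_1(z)=-Z(t,z,q_2)$ and $D_2(z)=-Z(t,q_1,z)$ are nonnegative on $[q_0,\infty)$. They satisfy $D_i(q_i)=0$ and

$$
D_1+D_2=2\Lambda t^{-\delta}W\ge2\Lambda t^{-\delta}.
$$

Let $\bar q=\max\{q_1,q_2\}$. By (4.1),

$$
\mathcal LD_1(q_1)+\mathcal LD_2(q_2)\ge\int_{\bar q}^\infty(D_1+D_2)\,Q_0\ge2\Lambda t^{-\delta}\kappa(t,\bar q).
$$

Equivalently,

$$
\mathcal Lk(q_1)-\mathcal Lk(q_2)\le\Lambda t^{-\delta}\big[\mathcal LW(q_1)+\mathcal LW(q_2)-2\kappa(t,\bar q)\big].
$$

Write $\Sigma=V(t,q_1)+V(t,q_2)$. Using (4.6), Lemma 4.1(a) and $t\partial_tV=\beta\gamma V$, we obtain

$$
\begin{aligned}
\frac{t^{1+\delta}}\Lambda\,\partial_tZ
&\le2C_0\varepsilon-2t\kappa(t,\bar q)+\delta(2+\varepsilon\Sigma)-\varepsilon\beta\gamma\Sigma\\
&\le\varepsilon\Big(2C_0+2-\frac{\beta\gamma}2\Sigma\Big)-2t\kappa(t,\bar q).
\end{aligned}
$$

If $\bar qt^\beta\ge\xi_1$, this is negative by the choice of $\xi_1$. Otherwise it is at most $\kappa_*-2\kappa_*<0$, by Lemma 4.1(b). Both cases contradict $\partial_tZ\ge0$. Since $q_0$ was arbitrary, (4.8) follows.

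*Step 2: convergence to a constant.* Put $\tilde k=k+\int_1^tm$, so that $\partial_t\tilde k=\mathcal L\tilde k$. Let $\ell(t)=\tilde k(t,t^{-\beta})$. By (4.8),

$$
|\tilde k(t,q)-\ell(t)|\le\Lambda t^{-\delta}(3+V(t,q)).\tag{4.9}
$$

Fix $t_0\ge1$. For $t\ge t_0$, consider the two functions

$$
u=\pm\big(\tilde k-\ell(t_0)\big)-\Lambda t_0^{-\delta}\big(4+V+C_0\log(t/t_0)\big).
$$

They are negative at $t_0$ and tend to $-\infty$ as $q\to\infty$, locally uniformly in $t$. By Lemma 4.1(a) they satisfy $\partial_tu<\mathcal Lu$. At a first zero in $\{q\ge q_0\}$ we would have $\partial_tu\ge0\ge\mathcal Lu$. So they stay negative.

It follows that $|\ell(t)-\ell(t_0)|\le C\Lambda t_0^{-\delta}$ for $t_0\le t\le2t_0$. Summing over dyadic intervals shows that $\ell(t)$ has a limit $\ell_\infty$, with $|\ell_\infty|\le C\Lambda$. Combined with (4.9), the same summation gives

$$
|\tilde k(t,q)-\ell_\infty|\le C\Lambda t^{-\delta}(1+V(t,q)).\tag{4.10}
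$$

*Step 3: decay of $k$ and $v$.* By (4.10), $k(t,\cdot)$ is bounded near $0$. Since $v(t,0+)=0$, equation (4.5) and Fubini's theorem give

$$
v(q)=G(q)\int_0^qk\,\frac H{G^2},\qquad m=\int_0^\infty k\,Q_0.\tag{4.11}
$$

Let $b(t)=\ell_\infty-\int_1^tm$, so that $k=b+(\tilde k-\ell_\infty)$. By (4.10), (4.11) and Lemma 4.1(a),

$$
\Big|\frac{db}{dt}+\kappa(t,0)\,b\Big|=\Big|\int_0^\infty(\tilde k-\ell_\infty)\,Q_0\Big|\le C\Lambda t^{-1-\delta}.
$$

Since $\kappa(t,0)\ge\kappa_*/t\ge2\delta/t$, integration gives $|b(t)|\le C\Lambda t^{-\delta}$. Hence $|k|\le C\Lambda t^{-\delta}(1+V)$. Finally, (4.11) and (4.2) give $|v(q)|\le\sup_{z\le q}|k(z)|$. ∎

## 5. Global contraction

**Theorem 5.1.** *For every $A\ge1$ there are $C,\delta>0$ such that any two solutions with $c_1,\tilde c_1\in\mathcal K_A$ satisfy*

$$
\sup_{\xi>0}\xi^{-\lambda}\Big|B_{S_{t,t^\beta}c_t}(\xi)-B_{S_{t,t^\beta}\tilde c_t}(\xi)\Big|\le Ct^{-\delta}\qquad(t\ge1).
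$$

*Proof.* It suffices to compare each solution with one reference solution, which we choose to have good lower bounds on $H$.

*Step 1: the reference datum.* By Lemma 2.1 there is $\sigma\in(0,\lambda)$ such that all members of $\mathcal K_A$ satisfy $B\le Cq^\sigma$ for $q\ge1$. Set

$$
a=1-\sigma/\rho\in(0,1),\qquad f(u)=u(1+u)^{-a},\qquad B^*(q)=f(q^\rho).
$$

The derivative $f'(u)=(1-a)(1+u)^{-a}+a(1+u)^{-1-a}$ is completely monotone, so $B^*$ is a Bernstein function. We have $B^*\sim q^\rho$ at $0$, and $q^\sigma/2\le B^*\le q^\sigma$ for $q\ge1$. Hence $\int B^*j<\infty$, and $B^*$ is the transform of some $c^*\in\mathcal M_\lambda$.

Direct computation gives

$$
P^*=\rho-\frac{a\rho q^\rho}{1+q^\rho}\ge\sigma .
$$

For $q\ge1$ we have $(B^*)'\le q^{\sigma-1}$, so $G^*=\mathcal DB^*\le Cq^{\sigma-\lambda}$. Thus $c^*\in\mathcal K_{A^*}$ for some $A^*\ge A$ depending only on $\lambda,\rho,A$.

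We claim that

$$
qH^*\ge q^\nu/C\quad(q\le1),\qquad qH^*\ge q^{-\lambda}B^*/C\quad(q\ge1).\tag{5.1}
$$

Restricting the integral $H^*=-\mathcal D((B^*)')$ to $r\ge q$ gives $H^*(q)\ge q^{1-\lambda}|(B^*)''(2q)|/\Gamma_\lambda$. Moreover,

$$
|(B^*)''(q)|=\rho(1-\rho)q^{\rho-2}f'(q^\rho)+\rho^2q^{2\rho-2}|f''(q^\rho)| .
$$

The second term gives (5.1) for $q\ge1$. The first gives it for $q\le1$ when $\rho<1$. For $\rho=1$ and $q\le1$, use $H^*(q)\ge H^*(1)$.

*Step 2: a path of solutions.* For $\theta\in[0,1]$, let $c^\theta_t$ be the solution with

$$
c_1^\theta=(1-\theta)c_1+\theta c^*\in\mathcal K_{A^*}.
$$

Sections 3 and 4 apply to these solutions, with constants independent of $\theta$. Since $M^\theta\le C/t$, Theorem A gives a constant $L$ such that

$$
d_\lambda(c_t^{\theta_1},c_t^{\theta_2})\le Ct^L|\theta_1-\theta_2|.\tag{5.2}
$$

Fix $\theta\in(0,1)$. For small $h\ne0$, let $v_h=h^{-1}\log(B^{\theta+h}/B^\theta)$. At time $1$,

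$$
v_h=h^{-1}\log(1+hv_{\rm in}),\qquad v_{\rm in}=\frac{B^*-B^0(1,\cdot)}{B^\theta(1,\cdot)} .
$$

Every $q^i\partial_q^iv_{\rm in}$ is bounded, and $v_{\rm in}(0+)=0$. At later times,

$$
\partial_tv_h=-(F^{\theta+h}-F^\theta)/h .
$$

Each $q^i\partial_q^iF$ is the integral of a function $x^\lambda\psi_i(qx)$ with $\psi_i(u)$ and $u\psi_i'(u)$ bounded. So (1.3) and (5.2) give

$$
|q^i\partial_q^i\partial_tv_h|\le C_it^L.\tag{5.3}
$$

By the Arzelà–Ascoli theorem, $v_h$ converges along some sequence $h\to0$ to a function $v$, locally uniformly with all $q$-derivatives. Each $q^i\partial_q^iv$ is continuous, and bounded on bounded time intervals.

*Step 3: $v$ is admissible.* In Steps 3 and 4, symbols without superscripts refer to $c^\theta$. Put

$$
w_h=\frac{B^{\theta+h}-B^\theta}h=B\,\frac{e^{hv_h}-1}h .
$$

Then $\partial_tv_h=\mathcal Dw_h-\int w_hj$. On $[1,T]$ we have $|w_h|+q|w_h'|\le C_{T,\theta}B$, and $w_h\to w:=Bv$. Dominated convergence gives (4.4).

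For $q\le1$, the same bounds give

$$
|w(q+r)-w(q)|\le C_{T,\theta}\min\{r^\rho,B(1+r)\}.
$$

Hence $\partial_tv=\mathcal Dw-\int wj\to0$ as $q\to0$. Together with (5.3) and $v_{\rm in}(0+)=0$, this shows $v(t,0+)=0$.

To bound $k$ on $[1,T]\times[q_0,\infty)$, it suffices to bound $G/(qH)$ for large $q$. For $q\ge1$ we have $B(1,q)\le CB^*(q)$, so

$$
P(1,q)\ge\frac{\theta B^*(q)P^*(q)}{B(1,q)}\ge\frac\theta C .
$$

Also $|\partial_tP|=qH\le G(t,q/2)\le Cq^{-\eta}$ for $q\ge2$. Therefore $P\ge\theta/C$ on $[1,T]$ for all sufficiently large $q$.

Hölder's inequality gives $B'\le G^\lambda H^{1-\lambda}$. For these large $q$, Lemma 3.1 then yields

$$
\Big(\frac{qH}G\Big)^{1-\lambda}\ge\frac{q^{1-\lambda}B'}G=P\,\frac{q^{-\lambda}B}G\ge\frac\theta C .
$$

So $v$ is admissible.

*Step 4: the initial size of $k$.* At time $1$ we have $|v|\le1/(\theta(1-\theta))$ and

$$
\frac GH\,v'=\frac G{qH}\cdot\frac{B^0B^*}{B^2}\,(P^*-P^0),\qquad H\ge\theta H^* .
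$$

For $q\le1$, the functions $B^0,B^*,B$ are all comparable to $q^\rho$, and $|P^*-P^0|\le Cq^\nu$. By (K1) and (5.1), $|Gv'/H|\le C/\theta$. For $q\ge1$, (K2) and (5.1) give

$$
\Big|\frac GH\,v'\Big|\le\frac{CB}{\theta B^*}\cdot\frac{B^0B^*}{B^2}=\frac{CB^0}{\theta B}\le\frac C{\theta(1-\theta)} .
$$

Thus Proposition 4.3 applies with $\Lambda=C/(\theta(1-\theta))$.

*Step 5: integration in $\theta$.* Fix $t$ and $\xi$, and let $\Phi(\theta)=\xi^{-\lambda}\hat B^\theta(t,\xi)$. By (1.3) and (5.2), $\Phi$ is Lipschitz on $[0,1]$ with constant $Ct^{L+1}$.

At each point of differentiability in $(0,1)$, its derivative equals $\xi^{-\lambda}\hat B^\theta(t,\xi)\,v(t,\xi t^{-\beta})$. By Proposition 4.3 and (4.3), this is at most $Ct^{-\delta}/(\theta(1-\theta))$ in absolute value. Therefore

$$
|\Phi(1)-\Phi(0)|\le C\int_0^1\min\Big\{t^{L+1},\frac{t^{-\delta}}{\theta(1-\theta)}\Big\}\,d\theta\le Ct^{-\delta}(1+\log t).
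$$

The same estimate holds with $\tilde c$ in place of $c$. The triangle inequality proves the theorem, with $\delta$ halved. ∎

## 6. Uniqueness and convergence

Call a solution on $(0,\infty)$ satisfying (1.4) a *$\rho$-entrance solution*.

**Lemma 6.1.** *There is $A_0=A_0(\lambda,\rho)$ such that every $\rho$-entrance solution has $c_1\in\mathcal K_{A_0}$.*

*Proof.* By (2.4), $M(t)\le2/((1-\lambda)t)$, which gives (K1). Since $B$ decreases in time, $B\le q^\rho$. Hence $qH\le F\le Cq^{\rho-\lambda}$, and

$$
B(t,q)=q^\rho\exp\Big(-\int_0^tF\Big),\qquad0\le\rho-P(t,q)=\int_0^tqH\le Ctq^{\rho-\lambda}.\tag{6.1}
$$

For $q\ge1$, the computation (3.1) with $t=1$ and $t_q=q^{\lambda-\rho}\le1$ gives (K2). If $\rho<1$, then (6.1) gives (K3).

Now let $\rho=1$. By (6.1), $xc_t$ is a probability measure. Put $E=(q-B)/q^2$. Since $u-1+e^{-u}\ge\frac13u\min\{1,u\}$,

$$
\int\min\{1,qx\}\,x\,dc_t\le3qE .
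$$

By Jensen's inequality,

$$
F\le q^{1-\lambda}\int\min\{1,qx\}^\lambda\,x\,dc_t\le q(3E)^\lambda .
$$

Thus $\partial_tE=BF/q^2\le(3E)^\lambda$. Since $E(0+,q)=0$, we get $E(1,q)\le C$. Letting $q\to0$ gives $M_2(c_1)\le C$.

Finally, $1-e^{-u}-ue^{-u}\le u^2/2$, and $B(1,q)\ge qB(1,1)$ for $q\le1$. Hence

$$
0\le1-P(1,q)\le\frac{M_2(c_1)}{2B(1,1)}\,q\qquad(q\le1).\tag{6.2}
$$

Since $B(1,1)\ge1/C$ by (6.1), this proves (K3). ∎

**Proof of uniqueness and self-similarity in Theorem 1(a).** If $c$ is a $\rho$-entrance solution, so is $c^{(T)}_t=S_{T,T^\beta}c_{Tt}$ for every $T>0$. Moreover,

$$
c_1=S_{T,T^\beta}\,c_T^{(1/T)} .
$$

Let $c$ and $\tilde c$ be two $\rho$-entrance solutions. By Lemma 6.1, Theorem 5.1 applies to $c^{(1/T)}$ and $\tilde c^{(1/T)}$ with constants independent of $T$. At time $T\ge1$ it gives

$$
\sup_qq^{-\lambda}|B_{c_1}(q)-B_{\tilde c_1}(q)|\le CT^{-\delta}.
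$$

Letting $T\to\infty$ shows $c_1=\tilde c_1$.

Taking $\tilde c=c^{(T)}$ now gives $S_{T,T^\beta}c_T=c_1$ for all $T>0$. So $c$ is self-similar and is determined by $c_1$. The asymptotics of its profile at $q=0$ follow from (6.1). ∎

Existence, and our convergence results, come from the following compactness lemma.

**Lemma 6.2.** *Let $(c^n_t)_{t\ge0}$ be families in $\mathcal M_\lambda$ whose transforms $B^n$ are nonincreasing in $t$. Assume:*

1. *$B^n(0,q)\to q^\rho$ for all $q$, and $B^n(0,q)\le Cq^{\rho_0}$ for $q\le1$, with $C$ and $\rho_0>\lambda$ independent of $n$.*
2. *$\sup_nM^n(t)<\infty$ for every $t>0$.*
3. *For all rational $t,q>0$,*
$$
\mathcal R^n(t,q):=B^n(t,q)-B^n(0,q)+\int_0^t(B^nF^n)(u,q)\,du\longrightarrow0 .
$$

*Then the $\rho$-entrance solution exists, and $B^n(t,q)$ converges to its transform for all $t,q>0$.*

*Proof.* The functions $B^n$ are locally uniformly bounded, monotone in $t$ and concave in $q$. By Helly's theorem, every subsequence has a further subsequence converging pointwise to some function $B$, with $B(t,q)\le q^\rho$.

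For $t>0$, $B(t,\cdot)$ is a Bernstein function, and $\int Bj<\infty$ by Fatou's lemma. It therefore has no constant or linear term. So it is the transform of a measure $c_t$ whose moment $M(t)$ is finite and nonincreasing.

By assumption 1 and dominated convergence in (2.1), $F^n(t,q)\to F(t,q)$. For fixed $q$, these quantities are bounded uniformly in $n$ and $t$. Hence

$$
B(t,q)=q^\rho-\int_0^t(BF)(u,q)\,du,
$$

first for rational $t,q$, and then for all $t,q>0$ by monotonicity and continuity. In particular $B$ is continuous and positive. By Lemma 2.3, $c_t$ is a $\rho$-entrance solution. Its uniqueness gives convergence of the whole sequence. ∎

**Proof of Theorem 2(b), and of existence in Theorem 1(a).** Consider the solutions $c^T_t=S_{T,s(T)}c_{Tt}$ as $T\to\infty$. Their initial transforms are

$$
B^T(0,q)=(1+o(1))\,\frac{B_{c_0}(q/s(T))}{B_{c_0}(1/s(T))}.
$$

Assumption 1 of Lemma 6.2 follows from regular variation and Potter's bounds [BGT, Theorem 1.5.6]. Assumption 2 follows from (2.4), and $\mathcal R^T=0$. So the lemma applies.

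Suitable data exist for each $\rho$: take $\delta_1$ if $\rho=1$, and $x^{-1-\rho}\mathbf 1_{x>1}\,dx$ otherwise. This completes the proof of Theorem 1(a).

Write $g=g_\rho$. We have shown $B^T(1,\cdot)\to B_g$ and $F^T(1,\cdot)\to F_g$. Since $G=M-F$, it remains to prove $M^T(1)\to M_\lambda(g)$.

For $q\ge1$ and $t_q=q^{\lambda-\rho}$, Lemma 6.2 and self-similarity give $B^T(t_q,q)\to q^\rho B_g(1)$. By (2.4) and (2.5),

$$
\limsup_{T\to\infty}G^T(1,q)\le\limsup_{T\to\infty}\frac{B^T(1,q)\,M^T(t_q)}{B^T(t_q,q)}\le Cq^{-\lambda}B_g(q).
$$

Thus every limit point of $M^T(1)$ lies between $F_g(q)$ and $F_g(q)+Cq^{-\lambda}B_g(q)$. Both bounds tend to $M_\lambda(g)$ as $q\to\infty$. ∎

**Proof of Theorem 2(a).** Here $B_{c_0}(q)\sim M_1q$, so part (b) applies with $\rho=1$ and the stated $s(t)$. The rescaled measures have mass one. Then (1.5) follows from this fact:

$$
M_1(c^n)=1\ \text{ and }\ B_{c^n}\to B_{g_1}\text{ pointwise}\quad\Longrightarrow\quad xc^n\to xg_1\text{ narrowly}.\tag{6.3}
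$$

To prove (6.3), note that concavity gives $B_{c^n}'\to B_{g_1}'$. These derivatives are the Laplace transforms of the probability measures $xc^n$ and $xg_1$. ∎

## 7. Classification of profiles and the converse

We use the elementary *convergence of types* principle. If $c^n\to c$ and $S_{1,a_n}c^n\to\tilde c$ in $\mathcal M_\lambda$, then $a_n\to a\in(0,\infty)$ and $\tilde c=S_{1,a}c$. Indeed, tightness keeps $a_n$ in a compact subset of $(0,\infty)$, and no nonzero finite measure on $(0,\infty)$ is invariant under a nontrivial dilation.

**Proof of Theorem 1(b).** Let $g$ be a profile with exponent $\beta$. Insert $B(t,q)=t^{-1-\beta\lambda}B_g(qt^\beta)$ into (2.3) at $t=1$. This gives

$$
\beta(P_g-\lambda)=1-F_g .
$$

Since $F_g$ is not constant, $\beta\ne0$. So $P_g(0+)=\rho:=\lambda+1/\beta\ne\lambda$. The bounds $P_g\le1$ and $B_g\le M_\lambda(g)q^\lambda$ force $\rho\in(\lambda,1]$. Thus $\beta>0$ and

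$$
P_g=\rho-F_g/\beta\quad\text{is decreasing, with }P_g(0+)=\rho.\tag{7.1}
$$

In particular, $B_g$ is regularly varying at $0$ with index $\rho$.

Apply Theorem 2(b) to the solution $S_{1+t,(1+t)^\beta}^{-1}g$. It shows that a sequence of dilates of $g$ converges to $g_\rho$. By convergence of types, $g$ is a dilate of $g_\rho$.

Finally, $g_\rho$ has infinite mass when $\rho<1$, and $S_{1,a}g_1$ has mass $a^{\lambda-1}$. So $g_1$ is the only profile of mass one. ∎

**Proof of Theorem 2(c).** *Step 1: the limit is a profile.* The function $\omega$ in (2.6) is continuous, homogeneous of degree zero, and takes values in $[(1-\lambda)/2,1]$. The hypothesis therefore implies that $\frac d{dt}(1/M)$ has a positive finite limit. Hence so does $tM(t)$, and

$$
\bar c_T:=S_{T,s(T)}c_T\longrightarrow g\quad\text{in }\mathcal M_\lambda
$$

for some $g$.

Let $(\mu_t)_{t\ge1}$ be the solution with $\mu_1=g$. By Theorem A, for each $t\ge1$,

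$$
S_{t,\,s(Tt)/s(T)}^{-1}\,\bar c_{Tt}=S_{T,s(T)}c_{Tt}\longrightarrow\mu_t .
$$

By convergence of types, $s(Tt)/s(T)$ has a limit $\chi(t)\in(0,\infty)$, and $\mu_t=S_{t,\chi(t)}^{-1}g$. The function $\chi$ is multiplicative, and it is continuous because $\mu_t$ is. Hence $\chi(t)=t^\beta$ for some $\beta$.

By scaling, the formula for $\mu_t$ defines a solution for all $t>0$. So $g$ is a profile. In particular $\beta>0$, and (7.1) holds with some $\rho\in(\lambda,1]$.

It remains to prove that $P(0,q)\to\rho$ as $q\to0$, since this implies regular variation. By (2.3),

$$
P(0,q)=P_{\bar c_T}(qs(T))+\int_0^TqH(t,q)\,dt.\tag{7.2}
$$

Also $P_{\bar c_T}\to P_g$ locally uniformly on $(0,\infty)$.

*Step 2: lower bound.* Fix $\varepsilon>0$. We have $s(2^{n+1})/s(2^n)\to2^\beta>1$. So for small $q$ we can choose $T=T(q)$, a power of $2$, with

$$
2^{-\beta-1}\varepsilon\le qs(T)\le\varepsilon,\qquad T(q)\to\infty\text{ as }q\to0 .
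$$

By (7.1) and (7.2), $\liminf_{q\to0}P(0,q)\ge P_g(\varepsilon)$. Letting $\varepsilon\to0$ gives $\liminf_{q\to0}P(0,q)\ge\rho$.

*Step 3: upper bound.* Fix $\rho_0\in(\lambda,\rho)$. By Step 2, $B(0,r)\le B(0,q)(r/q)^{\rho_0}$ whenever $r\le q$ and $q$ is small. Since $B$ decreases in time, (2.1) gives

$$
F(t,q)\le Cq^{-\lambda}B(0,q)\qquad\text{for all }t\ge0\text{ and small }q .
$$

Fix $\varepsilon>0$ and choose $T=\varepsilon q^\lambda/B(0,q)$, which tends to infinity as $q\to0$. Then

$$
\int_0^TqH\,dt\le\int_0^TF\,dt\le C\varepsilon .
$$

With $\xi=qs(T)$, it follows that

$$
\xi^{-\lambda}B_{\bar c_T}(\xi)=Tq^{-\lambda}B(T,q)\ge\varepsilon e^{-C\varepsilon}.
$$

By (1.3), the functions $\xi^{-\lambda}B_{\bar c_T}(\xi)$ converge uniformly to $\xi^{-\lambda}B_g(\xi)$, which vanishes at $0$ and at $\infty$. So $\xi$ stays in a compact subset of $(0,\infty)$ as $q\to0$.

Now (7.1) and (7.2) give $\limsup_{q\to0}P(0,q)\le\rho+C\varepsilon$. Let $\varepsilon\to0$. ∎

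## 8. Rate of convergence and universality

In this section $\rho=1$.

**Proof of Theorem 3.** The datum $c_0$ belongs to $\mathcal K_A$ for some $A\ge A_0$. Indeed, (K2) follows from $G(q)\le M_0(c_0)q^{-\lambda}$ and the monotonicity of $B$, and (K3) follows as in (6.2).

Shift time by one, and apply Theorem 5.1 to this solution and to the self-similar solution with profile $g_1$. This gives the first assertion.

Let $\Delta_t(q)=q^{-\lambda}|sB_{c_t}(q/s)-B_{g_1}(q)|$. We have just shown $\Delta_t\le C(1+t)^{-\delta}$. By Lemma 3.1 we also have $\Delta_t(q)\le C\min\{q^{1-\lambda},q^{-\eta}\}$. Taking the geometric mean of these bounds and using $M=\int Bj$, we obtain

$$
|(1+t)M(t)-M_\lambda(g_1)|\le C\int_0^\infty\Delta_t(q)\frac{dq}q\le C(1+t)^{-\delta/2}.
$$

Hence $\int_0^tM-M_\lambda(g_1)\log(1+t)$ has a finite limit.

Letting $q\to\infty$ in $B(t,q)=B(0,q)\exp(-\int_0^tF)$ gives

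$$
M_0(c_t)=M_0(c_0)\exp\Big(-\int_0^tM\Big).
$$

By the definition (1.2) of $\tau$, $M_\lambda(g_1)=(2-\tau)/(1-\lambda)$. The second assertion follows. ∎

**Proof of Theorem 4(a).** Put $\varepsilon=s_N/N$, so that $\varepsilon\to0$; we may assume $\varepsilon\le1$. Define

$$
c^N_t=\varepsilon\sum_i\delta_{X_i(T_Nt)/s_N}.
$$

This measure has mass one, and particles at $x$ and $y$ merge at rate $\varepsilon K(x,y)$. We have $B^N\le q$, $F^N\le q^{1-\lambda}$ and $B^N(0,q)=s_N(1-e^{-q/s_N})\to q$.

A merger lowers $B^N$ by $\varepsilon(1-e^{-qx})(1-e^{-qy})\le\varepsilon$. Summing over pairs of distinct particles, the drift of $B^N$ is

$$
-B^NF^N+\varepsilon\int x^\lambda(1-e^{-qx})^2\,dc^N_t .
$$

The last term is at most $\varepsilon q^{1-\lambda}$. The martingale part has predictable quadratic variation at most $\varepsilon tq^{2-\lambda}$. Hence $\mathcal R^N(t,q)\to0$ in probability.

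Enumerate the positive rational pairs as $(t_i,q_i)$. Then

$$
U_N:=\sum_{i\ge1}2^{-i}\min\{1,|\mathcal R^N(t_i,q_i)|\}\longrightarrow0\quad\text{in probability.}
$$

The process $M^N$ is nonincreasing. All rescaled masses are at most $1/\varepsilon$, and $\omega\ge(1-\lambda)/2$. So the drift of $M^N$ is at most

$$
-\frac{1-\lambda}2\Big[(M^N)^2-\varepsilon M_{2\lambda}(c^N_t)\Big]\le-\frac{1-\lambda}2\Big[(M^N)^2-M^N\Big].
$$

Jensen's inequality and ODE comparison give $\mathbb EM^N(t)\le1+2/((1-\lambda)t)$. Therefore $Y_N=\sum_{i\ge1}4^{-i}M^N(2^{-i})$ has bounded expectation.

Suppose the claimed convergence fails for some $f$. Then there is $\alpha>0$ such that, along a subsequence, the error exceeds $\alpha$ with probability greater than $\alpha$. Choose $L$ and $u_N\to0$ so that

$$
\mathbb P(Y_N\le L,\ U_N\le u_N)>1-\alpha\qquad\text{for large }N .
$$

For each large $N$ in the subsequence, pick one sample path lying in both events. These paths satisfy all the assumptions of Lemma 6.2. By that lemma and (6.3), their errors tend to zero, which is a contradiction. ∎

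**Proof of Theorem 4(b).** The rescaled family $c^T_t=S_{T,s(T)}c_{Tt}$ solves (1.1) with kernel

$$
K^T(x,y)=s(T)^{-\lambda}\tilde K(s(T)x,s(T)y),\qquad K/a\le K^T\le aK .
$$

The proof of Lemma 2.2 gives $M^T(t)\le C/t$ and $0\le-\partial_tB^T\le aB^TF^T$. It also shows that mass is conserved, so $c^T_t$ has mass one. Thus $B^T\le q$, $F^T\le q^{1-\lambda}$ and $B^T(0,q)\to q$. Assumptions 1 and 2 of Lemma 6.2 hold.

To check assumption 3, write

$$
\partial_tB^T+B^TF^T=\frac12\iint(K-K^T)(1-e^{-qx})(1-e^{-qy})\,dc^T_t\,dc^T_t.\tag{8.1}
$$

This is at most $aq^{2-\lambda}$ in absolute value. Fix $t,q>0$ and $\varepsilon\in(0,1)$. The contribution of $[\varepsilon,1/\varepsilon]^2$ tends to zero, by the uniform convergence of $K^T$ there.

For the complement, use $|K-K^T|\le aK$ and

$$
K(x,y)(1-e^{-qx})(1-e^{-qy})=\phi_1(x)\phi_2(y)+\phi_2(x)\phi_1(y),
$$

where $\phi_1=1-e^{-qx}$ and $\phi_2=x^\lambda\phi_1$. For $i=1,2$, the integrals $\int\phi_i\,dc^T_t$ are bounded uniformly in $T$, and

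$$
\int_{x<\varepsilon}\phi_i\,dc^T_t\le q\,\varepsilon^{1-\lambda}M^T(t),\qquad
\int_{x>1/\varepsilon}\phi_i\,dc^T_t\le\varepsilon^{1-\lambda}.
$$

So the complement contributes $O(\varepsilon^{1-\lambda})$, uniformly in $T$. Hence (8.1) tends to zero for each $t>0$, and dominated convergence gives assumption 3. Lemma 6.2 and (6.3) now give (1.5). ∎
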